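\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\bA{\mathbb{A}}\def\bL{\mathbb{L}}\def\bT{\mathbb{T}}\def\bP{\mathbb{P}}
\def\Gm{\mathbb{G}_{\mathrm{m}}}
\def\cA{\mathscr{A}}\def\cB{\mathscr{B}}\def\cE{\mathscr{E}}\def\cF{\mathscr{F}}
\def\cG{\mathscr{G}}\def\cK{\mathscr{K}}\def\cO{\mathscr{O}}\def\cP{\mathscr{P}}
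\def\cQ{\mathscr{Q}}\def\cW{\mathscr{W}}\def\cY{\mathscr{Y}}\def\fY{\mathfrak{Y}}
\def\q{\mathfrak{q}}\def\rH{\mathrm{H}}\def\HF{\mathrm{HF}}\def\T{\mathrm{T}}
\def\cHom{\mathcal{H}\mathrm{om}}\def\RG{\mathrm{R}\Gamma}\def\MS{\mathrm{SS}}
\def\Perv{\mathrm{Perv}}\def\Crit{\mathrm{Crit}}\def\Sym{\mathrm{Sym}}
\def\DR{\mathrm{DR}}\def\GL{\mathrm{GL}}\def\St{\mathrm{St}}
\def\cl{\mathrm{cl}}\def\red{\mathrm{red}}\def\vir{\mathrm{vir}}\def\ev{\mathrm{ev}}
\def\tU{\widetilde{U}}\def\tJ{\widetilde{J}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A degeneration formula for cohomological Donaldson--Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a Calabi--Yau threefold degenerate to a very general union of two threefolds along a K3 surface $S$. We compute the vanishing cycle cohomology of its moduli spaces of stable pairs, in every curve class, on the central fiber. The result is the abutment of a spectral sequence which starts from the cohomology of logarithmic Lagrangian intersections in the Hilbert schemes of $S$, and which categorifies the Li--Wu degeneration formula term by term. The main step is to show that the perverse pullbacks of Khan, Kinjo, Park and Safronov commute with nearby cycles after taking the cohomology of a proper moduli space. We also prove a logarithmic version of Behrend's theorem.
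\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Degeneration is one of the main tools for studying the Donaldson--Thomas (DT) invariants of a compact threefold. One breaks the threefold into two pieces along a surface $S$, and the formula of Li and Wu \cite{LW} expresses its invariants as intersection numbers in the Hilbert schemes $S^{[k]}$.

For a Calabi--Yau threefold the DT invariants are Euler characteristics. An oriented moduli space $X$ carries a perverse sheaf $\varphi_X$ \cite{BBDJS,KL}, and by Behrend's theorem \cite{Beh} the virtual count is the Euler characteristic of $\rH^\bullet(X,\varphi_X)$. In this paper we prove a degeneration formula for these cohomology groups.

\subsection*{Tyurin degenerations}

Donaldson and Thomas \cite{DT} modeled their invariant on the Casson invariant. In this analogy, developed further in \cite{Tyu}, a Heegaard splitting corresponds to a \defterm{Tyurin degeneration}. This is a flat projective family $\cY\to C$ over a smooth pointed curve $(C,0)$ such that:
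\begin{itemize}
\item $\cY$ is smooth, $\omega_{\cY/C}$ is trivial, and the fibers $\cY_c$ are smooth for $c\neq0$.
\item $\cY_0=Y_-\cup_SY_+$ is a reduced union of two smooth threefolds with $\rH^1(\cO)=\rH^2(\cO)=0$, meeting transversely in a K3 surface $S$.
\end{itemize}
Moduli of sheaves on $Y_\pm$ are Lagrangian in moduli of sheaves on $S$. The analog of the Atiyah--Floer conjecture is then the expectation that the DT cohomology of $\cY_c$ is the Floer cohomology of these two Lagrangians.

The relevant shifted symplectic geometry is available \cite{Cal,CZZ}. The cohomological comparison has been pursued by Kryczka and Sheshmani \cite{KrS,She}. The paper \cite{She} proves it for smooth projective relative moduli spaces and in explicit singular examples, and gives a conditional criterion in general. Two things make the general case difficult. The moduli spaces are proper only after $\cY_0$ is allowed to expand, and then they are symplectic only relative to a stack of expansions. Moreover, DT cohomology can jump even in a smooth family of threefolds.

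\subsection*{The degeneration formula}

To exclude jumping we say that $\cY_0$ is \defterm{general} if the map
\[\rH^3(\cY_0,\Q)\longrightarrow\rH^3(\cY_0,\cO)\]
is injective. This holds for a very general deformation of any central fiber (Lemma~\ref{lm:general}), so it does not restrict the deformation type of $\cY_c$.

Fix a numerical curve class $\beta\in N_1(\cY/C)$ and $n\in\Z$. Let $P\to C$ be the Li--Wu stack of stable pairs. Its fiber over $c\neq0$ is the moduli space $P_n(\cY_c,\beta)$ of \cite{PT}, and it has a morphism $\pi\colon P\to B$ to a stack of expansions. The central fiber $P_0$ is the union of the Lagrangian intersections
\[P^\eta_-\times_{S^{[k]}}P^\eta_+,\qquad P^\eta_\pm=P_{n_\pm}(Y_\pm/S,\beta_\pm),\]
over the splittings $\eta$ given by $\beta=\beta_-+\beta_+$ and $n=n_-+n_+-k$, where $k=\beta_\pm\cdot S$.

Khan, Kinjo, Park and Safronov \cite{KKPS} attach to an oriented exact $(-1)$-shifted symplectic fibration $\pi$ a \emph{perverse pullback} functor $\pi^\varphi$. We use it in Definition~\ref{def:HF} to define a graded vector space $\HF^\bullet(P^\eta_-,P^\eta_+)$. It is the vanishing cycle cohomology of the Lagrangian intersection, with a $!$-condition along the boundary of $P_-^\eta$ and a $*$-condition along the boundary of $P^\eta_+$. A \emph{logarithmic orientation} is an orientation on a root stack along the boundary (Definition~\ref{def:logor}); in the next statement $P$ and $B$ are replaced by such root stacks.

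\begin{maintheorem}\label{main:degeneration}
Let $\cY\to C$ be a Tyurin degeneration with $\cY_0$ general. For every $(\beta,n)$ the stack $P$ admits a logarithmic orientation, and for any such orientation the following holds for all but finitely many $c\in C$.
\begin{enumerate}
\item If $\psi\Q_B$ is the sheaf of nearby cycles of the stack of expansions, then
\[\rH^\bullet(P_n(\cY_c,\beta),\varphi)\cong\rH^\bullet(P_0,\pi^\varphi\psi\Q_B).\]
\item There is a spectral sequence
\[E_1=\bigoplus_\eta\HF^\bullet(P^\eta_-,P^\eta_+)\Longrightarrow\rH^\bullet(P_n(\cY_c,\beta),\varphi).\]
\item The Euler characteristics of the summands are the terms of the Li--Wu formula:
\[\chi\bigl(\HF^\bullet(P^\eta_-,P^\eta_+)\bigr)=\int_{S^{[k]}}\ev_*[P_-^\eta]^{\vir}\cdot\ev_*[P_+^\eta]^{\vir}.\]
\item If no pair in $P_0$ lives on a nontrivial expansion, then
\[\rH^\bullet(P_n(\cY_c,\beta),\varphi)\cong\bigoplus_\eta\rH^\bullet(P^\eta_-\times_{S^{[k]}}P^\eta_+,\varphi).\]
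\end{enumerate}
\end{maintheorem}

No assumption is made on the singularities of the moduli spaces. The theorem also holds for ideal sheaves, and Theorem~\ref{thm:complexes} gives part (1) for proper moduli of complexes of any nonzero rank. The isomorphisms depend on choices, and we do not study their compatibility with Hodge structures.

\subsection*{Perverse pullbacks and nearby cycles}

Part (1) rests on a general property of perverse pullbacks. Let $B$ be a smooth Artin stack over a curve $C$. By a \emph{compact fibration} we mean an oriented exact $(-1)$-shifted symplectic fibration $X\to B$ such that $X^{\cl}$ is a Deligne--Mumford stack proper over $C$, and such that $X^{\cl}$ and $B$ are global quotients (Definition~\ref{def:compact}). For $c\in C$ write $\Psi_c\colon\Perv(B)\to\Perv(B)$ for the nearby cycles along the fiber over $c$.

\begin{maintheorem}\label{main:nearby}
Let $\pi\colon X\to B$ be a compact fibration over $C$ and $\cG\in\Perv(B)$. Up to isomorphism, the graded $\rH^\bullet(X,\Q)$-module
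\[\rH^\bullet(X,\pi^\varphi\Psi_c\cG)\]
does not depend on $c\in C$.
\end{maintheorem}

There is no corresponding isomorphism of sheaves. For example, take $B=C=\bA^1$ and let $X$ be the relative critical locus of $x^3+y^3+tx$ on the blowup of $\bA^2$ at the origin. The DT sheaf of $X_t$ is supported on three points for $t\neq0$ and on the exceptional curve for $t=0$. Its cohomology has dimension $5$ in both cases. Exactness cannot be dropped either, as one sees from the zero locus of $t\alpha$ for a nonzero one-form $\alpha$ on an elliptic curve.

The proof must therefore be global, whereas $\pi^\varphi$ is glued from local charts. We show that, on a highly connected cover of $X$, the perverse pullback is given by the vanishing cycles of a single constructible complex (Theorem~\ref{thm:model}). Theorem~\ref{main:nearby} then follows by Morse theory. The complex is built from the intersection complex of a family of Gaussians over a Lagrangian Grassmannian. This idea is borrowed from the geometric Weil representation \cite{LL}. It is also related to the twisted generating functions of \cite{ACGK}, and it uses an extra variable as in \cite{Tam}. The device of checking an isomorphism of perverse sheaves on a cover with connected fibers is taken from \cite{KKPS}.

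\subsection*{A logarithmic Behrend theorem}

Let $\cA=[\bA^1/\Gm]$ and let $j\colon\mathrm{pt}\to\cA^k$ be the open point. Part (3) of Theorem~\ref{main:degeneration} is a case of the following result, which we deduce from Behrend's theorem.

\begin{maintheorem}\label{main:behrend}
Let $\pi\colon X\to\cA^k$ be a representable compact fibration over a point. Then
\[\deg\,[X]^{\vir}=\chi\bigl(\rH^\bullet(X,\pi^\varphi j_!\Q)\bigr).\]
\end{maintheorem}

\subsection*{Conventions}

We work over $\C$. Sheaves have coefficients in $\Q$ and live on the analytification of the classical truncation. Functors between them are derived. For a smooth morphism $p$ we write $p^\dag=p^*[\dim p]$. A \defterm{sign system} is the rank one local system of a $\mu_2$-torsor. Real covectors on a complex manifold are identified with holomorphic ones by taking real parts.

\section{Constructible sheaves}

In this section we collect the results on perverse pullbacks and microsupports that we need.

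\subsection{Perverse pullbacks}

Let $\pi\colon X\to B$ be a locally finitely presented morphism of derived Artin stacks. A relative exact $(-1)$-shifted symplectic structure $s$ is a function on $X$ together with a nullhomotopy of its relative differential, such that the induced two-form of degree $-1$ is nondegenerate. It gives a relative d-critical structure on $X^{\cl}\to B^{\cl}$. On a closed subscheme with ideal $I$ of a smooth $B$-scheme, such a structure is represented by a function modulo $I^2$. An orientation is a square root of $K_{X/B}=\det\bL_{X/B}$.

By \cite[Theorem A and \S\S5.3, 5.7, 6]{KKPS}, an oriented relative d-critical structure defines an exact functor $\pi^\varphi\colon\Perv(B)\to\Perv(X)$ with the following properties.
\begin{enumerate}
\item[(P1)] If $q\colon Z\to X^{\cl}$ is smooth, then $(\pi q)^\varphi\cong q^\dag\pi^\varphi$ for the pulled back structure and orientation.
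\item[(P2)] Perverse pullbacks satisfy base change for pushforwards along closed immersions into $B$.
\item[(P3)] If $B$ is smooth, there is a Lagrangian moment map $\mu\colon X\to\T^*B$ \cite{Par}, and $\pi^\varphi(\Q_B[\dim B])$ is the DT sheaf of the $(-1)$-shifted symplectic stack $X\times_{\T^*B}B$. For $B=\mathrm{pt}$ it is $\varphi_X$.
\item[(P4)] Suppose $X^{\cl}=\Crit_{U/B}(F)$ with the d-critical structure represented by $F$, where $p\colon U\to B$ is smooth. Then $\pi^\varphi\cG\cong\ell\otimes\bigoplus_{v\in\C}\varphi_{F-v}\,p^\dag\cG$ for a sign system $\ell$ which does not depend on $\cG$.
\end{enumerate}
In \cite{KKPS} property (P4) comes with a condition on the parity of $\dim(U/B)$. It can be removed by adding the square of a new variable to $F$ and applying the Thom--Sebastiani theorem.

\begin{definition}\label{def:compact}
Let $C$ be a smooth connected affine curve or a point. A \defterm{compact fibration over $C$} consists of morphisms $X\xrightarrow{\pi}B\to C$, with a relative exact $(-1)$-shifted symplectic structure and an orientation on $\pi$, such that:
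\begin{enumerate}
\item $B=[B'/H]$ with $B'$ a smooth affine variety and $H$ reductive.
\item $X^{\cl}=[X'/H']$ with $X'$ quasi-affine of finite type and $H'$ reductive.
\item $X^{\cl}$ is a Deligne--Mumford stack proper over $C$.
\end{enumerate}
\end{definition}

In this case $\bL_{X/B}$ is connective, so $\pi$ is quasi-smooth by self-duality.

\subsection{Relative microsupports}

Let $t$ be a holomorphic function on a complex manifold. For any bounded complex $\cF$ we put
\[\varphi_t\cF=(\RG_{\{\Re t\leq0\}}\cF)|_{t=0},\qquad\psi_t\cF=\cHom(\Q_{\{\Re t>0\}},\cF\otimes\Q_{\{\Im t=0\}})|_{t=0},\]
both extended by zero. For $\C$-constructible $\cF$ these are the usual vanishing and nearby cycles. We set $\Psi_c=\psi_t[-1]$, where $t$ is a local coordinate at $c\in C$.

We use the standard estimates for the microsupport $\MS$ from \cite[\S5.4]{KS}. We also need an estimate for a non-proper map, due to Tamarkin \cite[Theorem 1.16]{GS}.

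\begin{proposition}\label{prop:tamarkin}
Let $u\colon M\times\R^k\to M$ be the projection. If $(x;\xi)\in\MS(u_!\cF)$, then there are $(x_i,y_i;\xi_i,\zeta_i)\in\MS(\cF)$ with $(x_i;\xi_i)\to(x;\xi)$ and $\zeta_i\to0$.
\end{proposition}

Let $U$ be a complex manifold with a smooth morphism $p\colon U\to B$, and let $z$ be the coordinate on $\C$. For a complex $\cF$ on $U\times\C$, the \defterm{relative microsupport} $\MS_B(\cF)$ is the closure of the image of $\MS(\cF)$ under the bundle map
\[\rho\colon\T^*(U\times\C)\longrightarrow\Omega^1_{U/B}\times\T^*\C.\]
We write its points as $(x,z;\xi,\tau)$.

\begin{lemma}\label{lm:relative}
If $\cG$ is pulled back from $B$, then $\MS_B(\cF\otimes\cG)$ and $\MS_B(\cHom(\cG,\cF))$ are contained in $\MS_B(\cF)$. In particular, so is $\MS_B(\Psi_c\cF)$.
\end{lemma}
\begin{proof}
We have $\MS(\cG)\subset\ker\rho$. By \cite[Corollary 6.4.5]{KS}, a covector in either microsupport is, in local coordinates, a limit of $\zeta_i\pm\zeta_i'$. Here $(x_i;\zeta_i)\in\MS(\cF)$ and $(x_i';\zeta_i')\in\MS(\cG)$, the points $x_i,x_i'$ have the same limit, and $|x_i-x_i'||\zeta_i'|\to0$. Then $\rho_{x_i}(\zeta'_i)=(\rho_{x_i}-\rho_{x'_i})(\zeta'_i)$ tends to zero. So the image of the covector under $\rho$ is $\lim\rho_{x_i}(\zeta_i)$.
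\end{proof}

Put $\Phi\cF=\bigoplus_{v\in\C}\varphi_{z-v}\cF$. Its stalk at $(x,z)$ vanishes unless $(x,z;0,\tau)\in\MS_B(\cF)$ for some $\tau\neq0$. We call $\cF$ \defterm{negligible} if it is pulled back from $U$, or equivalently if $\MS(\cF)\subset\{\tau=0\}$. We write $\cF\equiv\cF'$ if the two complexes are joined by a chain of morphisms with negligible cones. Negligible complexes are killed by $\Phi$, and they are preserved by the operations in Lemma~\ref{lm:relative}.

\section{Global models}\label{sec:model}

Throughout this section $\pi\colon X\to B$ is a compact fibration with exact structure $s$, and $d$ is a positive integer. Our goal is to describe $\pi^\varphi$ without gluing.

\subsection{Affine covers}

Let $q\colon J\to J'$ be a smooth morphism. An \defterm{exhaustion} of $q$ is a $C^\infty$ function $r\geq0$ on $J$ such that $(q,r)$ is proper and the differential of $r$ along the fibers of $q$ vanishes only where $r=0$. Exhaustions are preserved by base change. The sum of exhaustions of two composable morphisms is an exhaustion of the composite, because a zero of $r$ is a minimum. A \defterm{$d$-cover} is a smooth morphism which has an exhaustion and which is topologically a composite of fiber bundles with $d$-connected fibers.

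An affine space bundle is a $d$-cover: take the squared distance from a $C^\infty$ section. For another example consider the affine variety
\[\St=\{(A,A')\in\mathrm{Mat}_{N\times l}\times\mathrm{Mat}_{l\times N}\mid A'A=1\}.\]
It is $2(N-l)$-connected and has a free $\GL_l$-action. The function
\[r=\|A-A'^*\|^2=\|A\|^2+\|A'\|^2-2l\]
is proper and $\mathrm{U}(l)$-invariant. At a critical point, differentiation along $\GL_N$ gives $AA^*=A'^*A'$. Hence $AA^*A=A'^*$ and $(A^*A)^2=1$, so that $A=A'^*$ and $r=0$. Reducing the structure group to $\mathrm{U}(l)$, we see that the $\St$-bundle associated with a $\GL_l$-torsor is a $d$-cover for large $N$.

\begin{proposition}\label{prop:cover}
There exist an affine scheme $V$ smooth over $B$, a vector bundle $W$ on $V$ with a connection $\nabla$ and a section $\sigma$, a function $f$ on $V$, and a map $\theta\colon W\to\Omega^1_{V/B}$, such that:
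\begin{enumerate}
\item The zero scheme $J$ of $\sigma$ has a $d$-cover $q\colon J\to X^{\cl}$ over $B$.
\item $d_Bf=\theta(\sigma)$, and $f$ represents the d-critical structure $q^*s$.
\item Put $\Theta(w,w')=\theta(w)+\langle w',\nabla\sigma\rangle$, and let $\Theta^*$ be its adjoint for the standard symplectic form on $W\oplus W^\vee$. At every point of $J$ the sequence
\begin{equation}\label{eq:monad}
0\to\T_{J/X}\to\T_{V/B}\xrightarrow{\Theta^*}W\oplus W^\vee\xrightarrow{\Theta}\Omega^1_{V/B}\to\Omega^1_{J/X}\to0
\end{equation}
is exact. In particular, $\ker\Theta$ is Lagrangian along $J$.
\end{enumerate}
\end{proposition}
\begin{proof}
Embed $H$ and $H'$ in some $\GL_l$. The quotient $B^+=(B'\times\St)/H$ is an affine scheme, and $X^+=(X'\times\St)/H'$ is quasi-affine. So $X^+\times_BB^+$ is a quasi-affine $d$-cover of $X^{\cl}$. By \cite{Jou} there is an affine space bundle over it whose total space $J$ is affine.

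The smooth morphism $J\to X^{\cl}\times_BB^+$ lifts to a smooth morphism $\tJ\to X\times_BB^+$ from a derived affine scheme. Indeed, the obstructions along the Postnikov tower lie in higher coherent cohomology groups of $J$. Choose a closed immersion of $\tJ$ into an affine space $V$ over $B^+$. It is quasi-smooth. After replacing $V$ by an affine \'etale neighborhood of $J$, the conormal bundle on $J$ extends to a vector bundle $W^\vee$ on $V$. Since $W^\vee$ is projective, its map to the conormal bundle lifts to the fiber of $\cO_V\to\cO_{\tJ}$. This gives a section $\sigma$ of $W$, and $\tJ$ is its derived zero locus after shrinking $V$.

Thus $\cO_{\tJ}=\Sym(W^\vee[1])$, and a connection identifies $\bL_{\tJ/B}$ with the cone of $\nabla\sigma\colon W^\vee\to\Omega^1_{V/B}$ over this algebra. The pullback of $s$ is given by a function $f$ on $V$ and an element of degree $-1$ of the cone which bounds $d_Bf$. This element is a pair $(\theta,g)$ of sections of $W^\vee\otimes\Omega^1_{V/B}$ and $W^\vee$. Viewing $g$ as an element of degree $-1$ of $\cO_{\tJ}$ and subtracting its coboundary, we may assume $g=0$. This gives (2).

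On $J$, the two-form defines a map $\bT_{\tJ/B}\to\bL_{\tJ/B}[-1]$ with components $\pm\theta^\vee$ and $\theta$. Its cone consists of the three middle terms of \eqref{eq:monad}. On the other hand, this map is the composite
\[\bT_{\tJ/B}\longrightarrow q^*\bT_{X/B}\cong q^*\bL_{X/B}[-1]\longrightarrow\bL_{\tJ/B}[-1].\]
So its cone is an extension of $\Omega^1_{J/X}[-1]$ by $\T_{J/X}[1]$, which gives (3).
\end{proof}

\subsection{Critical charts}

Let $n$ be the rank of $W$. In the Lagrangian Grassmannian bundle of $W\oplus W^\vee$ over $V$, let $U$ be the open set of those $\Lambda$ on which $\Theta$ is injective. Let $p\colon U\to B$ be the projection and put $Z=U\times_VJ$. The points of $Z$ are the Lagrangian complements to $\ker\Theta$. Hence $Z^{\red}\to J^{\red}$ is an affine space bundle, and the composite $q\colon Z\to X^{\cl}$ is a $d$-cover.

A pair of symmetric maps $a\colon W\to W^\vee$ and $b\colon W^\vee\to W$ defines a Lagrangian subspace
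\[\Lambda_{a,b}=\{(y+bay,\,ay)\mid y\in W\}.\]
Let $U'\subset\Sym^2W^\vee\oplus\Sym^2W$ be the open set where $\Lambda_{a,b}\in U$. Equivalently, $U'$ parametrizes pairs $(\Lambda,b)$ with $\Lambda\in U$ for which the map
\[\mathrm{pr}_b\colon\Lambda\to W,\qquad(w,w')\mapsto w-bw'\]
is invertible. So $e\colon U'\to U$ is smooth and surjective with connected fibers. Put $Z'=e^{-1}(Z)$.

Let $u\colon\tU\to U'$ be the total space of $W^\vee\oplus W$, with fiber coordinate $y=(y_1,y_2)$. For $w\in W$ define
\[\q(w,y)=\langle y_1,w-y_2\rangle-\tfrac12\langle y_1,by_1\rangle+\tfrac12\langle ay_2,y_2\rangle,\]
and let $F=f+\q(\sigma,y)$, a function on $\tU$. The partial derivatives of $\q$ are
\begin{equation}\label{eq:derivatives}
\partial_{y_1}\q=w-y_2-by_1,\qquad\partial_{y_2}\q=ay_2-y_1,\qquad\partial_a\q=\tfrac12y_2^{\otimes2},\qquad\partial_b\q=-\tfrac12y_1^{\otimes2}.
\end{equation}

\begin{lemma}\label{lm:chart}
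We have $\Crit_{\tU/B}(F)=Z'$, embedded by the zero section, and $F$ represents the pullback of $s$. Near $Z'$ the section $d_BF$ takes values in a subbundle of $\Omega^1_{\tU/B}$ whose restriction to $Z'$ annihilates $\T_{Z'/X}$.
\end{lemma}
\begin{proof}
By \eqref{eq:derivatives}, a critical point has $y=0$ and then $\sigma=0$. Since $d_Bf=\theta(\sigma)$ and $\q$ is quadratic, we can write $d_BF=\widetilde\Theta(\sigma,y_1,y_2)$ for a bundle map $\widetilde\Theta\colon W\oplus W^\vee\oplus W\to\Omega^1_{\tU/B}$. Along $Z'$ its components along $U'$ and along the fibers of $u$ are
\[\widetilde\Theta(w,y_1,y_2)=\bigl(\Theta(w,y_1),\ w-y_2-by_1,\ ay_2-y_1\bigr).\]
If this vanishes, then $(w,y_1)\in\Lambda_{a,b}\cap\ker\Theta=0$, and so $y_2=0$ as well. Hence $\widetilde\Theta$ is the inclusion of a subbundle near $Z'$. It follows that the critical scheme has the ideal $I=(\sigma,y)$, and $F\equiv f$ modulo $I^2$. The subbundle annihilates $\T_{Z'/X}$ by \eqref{eq:monad}.
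\end{proof}

\subsection{Gaussian sheaves}

The function $F$ does not descend along $e$. We will show that its pushforward along $u$ does, up to negligible complexes and a sign system. Fix a real analytic Hermitian metric on $W$ over $V$, and define complexes on $U'\times\C$ by
\[\cK'=(u,F)_!\Q_{\tU}[2n],\qquad\cK'_{\mathrm{in}}=(u,F)_!\Q_{\{|y|\leq1\}}[2n],\qquad\cK'_{\mathrm{out}}=(u,F)_!\Q_{\{|y|>1\}}[2n].\]
They form a distinguished triangle $\cK'_{\mathrm{out}}\to\cK'\to\cK'_{\mathrm{in}}$.

\begin{lemma}\label{lm:infinity}$ $
\begin{enumerate}
\item If $(x,z;\xi,\tau)\in\MS_B(\cK')$ and $\tau\neq0$, then there is a $y$ such that $z=F(x,y)$, $\partial_yF(x,y)=0$ and $\xi=-\tau\,d_BF(x,y)$.
\item $\MS_B(\cK'_{\mathrm{out}})$ contains no point with $\xi=0$ and $\tau\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Trivialize $W$ locally and apply Proposition~\ref{prop:tamarkin} to the constant sheaf on the graph of $F$. A conormal covector of the graph has the form $\tau(dz-dF)$. By \eqref{eq:derivatives}, its component along $(a,b)$ has norm at least $\delta|\tau||y|^2$, with $\delta>0$ locally uniform. So the sequence $y_i$ in Proposition~\ref{prop:tamarkin} is bounded when $\tau\neq0$, and we may pass to a limit. The $(a,b)$-directions are tangent to the fibers over $B$. Thus the same bound shows that the set described in (1) is closed in $\{\tau\neq0\}$. This proves (1).

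Cutting along $|y|=1$ adds multiples of $d|y|^2$, which has no component along $(a,b)$. So on $\MS(\cK'_{\mathrm{out}})$ this component has norm at least $\delta|\tau|$. This proves (2).
\end{proof}

By \eqref{eq:monad} we have $q^*K_{X/B}\cong\det\Lambda\otimes\det W$ on $Z^{\red}$. The orientation therefore shows that $\det W\otimes(\det\Lambda)^{-1}$ has a square root on an analytic neighborhood of $Z$. From now on we allow $U$ to be replaced by such neighborhoods, and $U'$ by their preimages.

\begin{proposition}\label{prop:gaussian}
There are a $\C$-constructible complex $\cK$ on $U\times\C$ and a sign system $\ell'$ on $U'$ such that $e^*\cK\equiv\ell'\otimes\cK'$.
\end{proposition}
\begin{proof}
Write $W_U$ and $W_{U'}$ for the total spaces of $W$ over $U$ and $U'$. Let $U^\circ\subset U$ be the dense open set where the projection $\mathrm{pr}_0\colon\Lambda\to W$ is invertible. Over $U^\circ$ consider the hypersurface
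\[\Gamma=\{(\Lambda,w,\tfrac12\langle w',w\rangle)\mid(w,w')\in\Lambda\}\subset W_{U^\circ}\times\C.\]
Let $\ell$ be the sign system on $U^\circ$ of square roots of $\det\mathrm{pr}_0$, and $\ell'$ the sign system on $U'$ of square roots of $\det\mathrm{pr}_b$. Both are defined using the chosen square root of $\det W\otimes(\det\Lambda)^{-1}$. Let $\cW$ be the intersection complex of $(\Gamma,\ell)$ on $W_U\times\C$.

Let $\cW'$ be the $!$-pushforward of the constant perverse sheaf along the map
\[W_{U'}\times_{U'}\tU\longrightarrow W_{U'}\times\C,\qquad(w,y)\mapsto(w,\q(w,y)).\]
It is algebraically constructible before $U$ is shrunk. We determine the simple constituents of its perverse cohomology sheaves.

Over $e^{-1}(U^\circ)$ the function $\q$ is a nondegenerate quadratic polynomial in $2n$ variables $y$. Its critical value is $\frac12\langle w',w\rangle$, and its discriminant is
\[\pm\det(1+ba)=\pm\det\mathrm{pr}_0/\det\mathrm{pr}_b.\]
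The pushforward of the constant sheaf along a split quadratic form is constant away from the origin, because some $\Gm$-action scales the form with weight one. Its vanishing cycles at the origin form the orientation line of the form. Completing the square, we find that over $e^{-1}(U^\circ)$ exactly one constituent is not negligible. It lies in perverse degree zero and is the local system $\ell\otimes\ell'$ on $e^{-1}(\Gamma)$.

Now consider a constituent supported over the complement of $e^{-1}(U^\circ)$. The proof of Lemma~\ref{lm:infinity}(1) also applies to $\cW'$. It shows that the part $\tau\neq0$ of $\MS(\cW')$ lies in the image of $\C^\times\times\{\partial_y\q=0\}$. The locus $\{\partial_y\q=0\}$ is a vector bundle of rank $n$ over $U'$. So over the complement of $e^{-1}(U^\circ)$ this image has dimension at most $\dim U'+n$. But the microsupport of a perverse sheaf on $W_{U'}\times\C$ has pure dimension $\dim U'+n+1$. Hence the constituent is negligible.

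Intermediate extensions of negligible perverse sheaves are negligible. So the only constituent of $\cW'$ which is not negligible is $\ell'\otimes e^\dag\cW$, and it occurs once, in degree zero. Perverse truncation and a composition series give $\cW'\equiv\ell'\otimes e^\dag\cW$.

Define $\cK$ to be the $*$-pullback of $\cW[-\dim U-n]$ along $(x,z)\mapsto(\sigma(x),z-f(x))$. The claim follows by proper base change.
\end{proof}

\subsection{Comparison with perverse pullbacks}

We identify $Z$ with the graph of $f|_Z$ in $U\times\C$.

\begin{theorem}\label{thm:model}
After shrinking $U$ around $Z$ and twisting $\cK$ by a sign system, the following holds.
\begin{enumerate}
\item Let $(x_i,z_i;\xi_i,\tau_i)\in\MS_B(\cK)$ with $x_i\to x$, $\xi_i\to0$ and $|\tau_i|\to1$. Then $x\in Z$ and $z_i\to f(x)$. If the $\xi_i$ are nonzero, every limit point of $\xi_i/|\xi_i|$ annihilates $\T_{Z/X,x}$.
\item For every $\cG\in\Perv(B)$ we have $\Phi(\cK\otimes p^\dag\cG)\cong q^\dag\pi^\varphi\cG$.
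\item For every $\cG\in\Perv(B)$ and $c\in C$ we have $\Phi\Psi_c(\cK\otimes p^\dag\cG)\cong q^\dag\pi^\varphi\Psi_c\cG$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Lift $x_i$ to a convergent sequence in $U'$ and apply Lemma~\ref{lm:infinity}(1) to obtain $y_i$. The last two formulas in \eqref{eq:derivatives} give $y_i\to0$, and the first then gives $\sigma(x)=0$. The remaining claims follow from Lemma~\ref{lm:chart}.

(2) By (1) and Lemma~\ref{lm:relative}, the left-hand side is supported on $Z$. By Lemmas~\ref{lm:infinity}(2) and~\ref{lm:relative}, the complex $\cK'_{\mathrm{out}}$ does not contribute to its pullback along $e$. The map $(u,F)$ is proper on $\{|y|\leq1\}$, so its pushforward commutes with vanishing cycles. On $\{|y|\leq1\}$ the sheaf is constant in the $(a,b)$-directions, and $F$ is a submersion in these directions away from $y=0$. So its vanishing cycles are supported on $y=0$. Thus
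\[e^\dag\Phi(\cK\otimes p^\dag\cG)\cong\ell'\otimes\bigoplus_v\varphi_{F-v}(\tU\to B)^\dag\cG.\]
In particular, $\Phi(\cK\otimes p^\dag\cG)$ is perverse. By Lemma~\ref{lm:chart}, (P4) and (P1), there is a sign system $\ell''$ on $Z'$, independent of $\cG$, such that
\begin{equation}\label{eq:upstairs}
e^\dag\Phi(\cK\otimes p^\dag\cG)\cong\ell''\otimes e^\dag q^\dag\pi^\varphi\cG.
\end{equation}

We claim that $\ell''$ is trivial on $e^{-1}(x)$ for each $x\in Z$. Take for $\cG$ the intersection complex of the $H$-orbit in $B'$ corresponding to $p(x)$. The preimage of this orbit in $\tU$ is a manifold, and the points of $e^{-1}(x)$ are critical for the restriction of $F$ to it. The vanishing cohomology at a critical point is nonzero \cite{AC}. So both sides of \eqref{eq:upstairs} have nonzero stalks along $e^{-1}(x)$. Pullbacks along $e$ are constant on this fiber, and the claim follows.

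Since $e$ is a submersion with connected fibers, $\ell''$ descends to $Z$. It extends to a neighborhood of $Z$, and we absorb it into $\cK$. The functor $e^\dag$ is fully faithful on perverse sheaves \cite[Proposition 4.2.5]{BBD}, so \eqref{eq:upstairs} descends to $Z$.

(3) By (2) it suffices to show that $\Phi$ inverts the natural map
\[\cK\otimes p^\dag\Psi_c\cG\longrightarrow\Psi_c(\cK\otimes p^\dag\cG).\]
This can be checked on $U'$. Both sides are negligible when $\cK$ is replaced by a negligible complex. So it is enough to treat $\cK'_{\mathrm{out}}$ and $\cK'_{\mathrm{in}}$. For the former, $\Phi$ kills both sides by Lemmas~\ref{lm:infinity}(2) and~\ref{lm:relative}. For the latter, the map is an isomorphism, because nearby cycles commute with pullback to a ball bundle and with proper pushforward.
\end{proof}

\section{Specialization}

In this section we prove Theorems~\ref{main:nearby} and~\ref{main:behrend}.

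\subsection{Nearby cycles}

\begin{proof}[Proof of Theorem~\ref{main:nearby}]
Let $t$ be any local coordinate centered at a point $0\in C$. We will show that the module at $0$ is isomorphic to the module at $t=c$ for all small real $c>0$. Applied at every point and in every direction, this shows that the isomorphism class is constant along straight segments in a coordinate disk. The theorem follows since $C$ is connected.

\emph{Step 1: Setup.} Take $U,Z,\cK$ from Theorem~\ref{thm:model}, with $d>2\dim X^{\cl}+1$. Shrink $U$ so that the classes in $q^*\rH^\bullet(X)$ extend to it. An exhaustion of $q$ is proper over $C$, because $X^{\cl}$ is. Extend it to a nonnegative $C^\infty$ function on $U$ which is proper over $C$, and approximate this in the fine $C^1$ topology by a real analytic function $r$. Then $r$ is bounded below and proper over $C$, and
\begin{equation}\label{eq:submersive}
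dr|_{\T_{Z/X}}\neq0\quad\text{on }Z\cap\{r\geq1\}.
\end{equation}
For $R>1$, the flow of a vector field tangent to the fibers of $q$ retracts $Z$ onto $Z\cap\{r\leq R\}$. Since $q$ is a $d$-cover, it follows that for every $\cF\in\Perv(X)$ the map
\begin{equation}\label{eq:truncation}
\rH^i(X,\cF)\longrightarrow\rH^i(Z\cap\{r\leq R\},q^*\cF)
\end{equation}
is an isomorphism for $i\leq\dim X^{\cl}$. The source vanishes for larger $i$.

Put $\cK_\cG=\cK\otimes p^\dag\cG$ and
\[\cK_0=\Psi_0\cK_\cG,\qquad\cK_c=\cK_\cG|_{t=c}[-1]\quad(c>0).\]
For small $c>0$ we have $\Psi_c\cG=\cG|_{t=c}[-1]$. So Lemma~\ref{lm:relative} and Theorem~\ref{thm:model} give, for all small $c\geq0$,
\begin{equation}\label{eq:Kc}
\MS_B(\cK_c)\subset\MS_B(\cK),\qquad\Phi\cK_c\cong q^\dag\pi^\varphi\Psi_c\cG.
\end{equation}
The function $f|_Z$ is pulled back from $X^{\cl}$, whose image in $C\times\bA^1$ is finite over $C$. Thus the set $f(X_c)$ is finite, and it is close to $f(X_0)$ for small $c$. Fix $v\in f(X_0)$.

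\emph{Step 2: The boundary.} Choose a complex analytic Whitney stratification of $U\times\C$ adapted to $\cK_\cG$ and $\cK_0$, such that $\{t=0\}$ and $\{t=0,z=v\}$ are unions of strata. It satisfies Thom's condition $a_t$ by \cite[Th\'eor\`eme 4.2.1]{BMM}. By Sard's theorem there is an $R_0>1$ which is a regular value of $r$ on all strata in $\{t=0,z=v\}$. We claim that there is an $\epsilon>0$ with the following property:
\begin{itemize}
\item[($*$)] If $0\leq c<\epsilon$ and $\lambda\,dr+\Re(\tau\,dz)\in\MS(\cK_c)$ at a point with $|r-R_0|<\epsilon$ and $|z-v|<\epsilon$, then $\lambda=0$.
\end{itemize}

Suppose not. Then there are such covectors at points $(x_i,z_i)$ with $c_i\to0$, $r(x_i)\to R_0$ and $z_i\to v$, where $\lambda_i\neq0$ and $|\lambda_i|+|\tau_i|=1$. Since $r$ is proper over $C$, we may assume that $(x_i,\lambda_i,\tau_i)$ converges to some $(x,\lambda,\tau)$. Each covector is conormal to the intersection of a stratum with $\{t=c_i\}$. By Thom's condition, or by Whitney's condition (a) if $c_i=0$, the limit is conormal to the stratum through $(x,v)$. On this stratum $dz=0$ and $dr\neq0$, so $\lambda=0$ and $|\tau|=1$.

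We may now apply Theorem~\ref{thm:model}(1) with $\xi_i=\lambda_i\,d_Br(x_i)$. It gives $x\in Z$. By \eqref{eq:submersive} we have $d_Br(x)\neq0$, so $\xi_i\neq0$ for large $i$. Then the same statement says that $dr(x)$ annihilates $\T_{Z/X,x}$. This contradicts \eqref{eq:submersive} and proves ($*$).

\emph{Step 3: Splitting into vanishing cycles.} Choose $R>1$ with $|R-R_0|<\epsilon$. Choose a closed disk $D$ centered at $v$, of radius less than $\epsilon$ and containing no other point of $f(X_0)$, and choose $w\in\partial D$. Put
\[\cQ_c=(r,z)_*\cK_c,\qquad\cP_c=z_*(\cQ_c\otimes\Q_{\{r\leq R\}}),\qquad M_c=\operatorname{fib}\bigl(\RG(D,\cP_c)\to(\cP_c)_w\bigr).\]
Both pushforwards are proper on the supports. By ($*$), the complex $\cQ_c$ is constant in the $r$-direction near $\{R\}\times D$. By \eqref{eq:Kc} and Theorem~\ref{thm:model}(1), a nonzero covector $\Re(\tau\,dz)$ lies in $\MS(\cQ_c)$ only where $z\in f(X_c)$. Hence $\cP_c$ is locally constant near $D$ away from $f(X_c)$. Moreover, cutting $\cQ_c$ at $r=R$ commutes with vanishing cycles in $z$.

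For small $c$ the set $f(X_c)$ avoids $\partial D$. A system of disjoint paths from $w$ to the points of $f(X_c)\cap D$ then gives
\begin{equation}\label{eq:splitting}
M_c\cong\bigoplus_{v'\in D}\varphi_{z-v'}\cP_c\cong\bigoplus_{v'\in D}\RG(\{r\leq R\},\varphi_{z-v'}\cK_c).
\end{equation}

\emph{Step 4: Continuity at $c=0$.} Restrict $(t,r,z)_*\cK_\cG[-1]$ to $\{t>0\}$, and let $\cQ$ be its $*$-pushforward along the open immersion $\jmath$ of $\{t>0\}$ into $\R\times\R\times\C$. Near $t=0$ this complex is $\R$-constructible, and its restriction to $t=c$ is $\cQ_c$ for all small $c\geq0$. Let $\cB$ be the constant sheaf on $\R\times(-\infty,R]\times(D\setminus\{w\})$, extended by zero. Then $M_c$ is the stalk of $t_*(\cQ\otimes\cB)$ at $c$.

By Sard's theorem, for generic $(R,w)$ all faces of this region are transverse to a stratification adapted to $\cQ$. In that case \cite[Proposition 5.4.14]{KS} gives
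\[\cQ\otimes\cB\cong\cHom(\cHom(\cB,\Q),\cQ),\]
so $\cQ\otimes\cB$ is again a $*$-pushforward along $\jmath$. Thus $t_*(\cQ\otimes\cB)$ is a constructible complex which is the $*$-pushforward of its restriction to $\{t>0\}$. Therefore $M_0\cong M_c$ for small $c>0$.

Now sum \eqref{eq:splitting} over $v\in f(X_0)$, using disjoint disks, and apply \eqref{eq:Kc} and \eqref{eq:truncation}. This gives the required isomorphism. Steps 3 and 4 are natural for morphisms $\cK_\cG\to\cK_\cG[i]$, so it commutes with cup product by classes on $U$. Hence it is $\rH^\bullet(X)$-linear.
\end{proof}

\begin{corollary}\label{cor:independence}
Let $\pi\colon X\to B$ be a compact fibration over a point. Up to isomorphism, $\rH^\bullet(X,\pi^\varphi\cG)$ depends only on the morphism $\pi$, the orientation and $\cG$. It does not depend on the exact symplectic structure.
\end{corollary}
\begin{proof}
Given two such structures $s_0,s_1$, consider the exact two-form $(1-t)s_0+ts_1$ on $X\times\bA^1\to B\times\bA^1$. Since $X$ is proper, it is nondegenerate over a Zariski open set $C\subset\bA^1$ containing $0$ and $1$. Apply Theorem~\ref{main:nearby} to $\cG\boxtimes\Q_C[1]$ and use (P2).
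\end{proof}

\subsection{Euler characteristics}\label{sec:euler}

Here and in Section~\ref{sec:CY} we use the following construction. Let $X^{\cl}\to B$ satisfy conditions (1)--(3) of Definition~\ref{def:compact}. Embedding the $H$-torsor over $X'$ equivariantly in the product of $B'$ and a representation, we realize $X^{\cl}$ as a closed substack of a Deligne--Mumford stack smooth over $B$. This stack need not be separated. However, the fibers $X_c^{\cl}$ are compact and separated. By the shrinking argument of \cite{WB}, small orbifold charts centered on $X_c^{\cl}$ glue to a separated complex orbifold $N$ which is \'etale over the ambient stack and contains $X^{\cl}_c$. We call $N$ a \defterm{tube} around $X_c$.

We will use Behrend's theorem \cite[Theorem 4.18]{Beh} in the following form. Let $X$ be a proper $(-1)$-shifted symplectic Deligne--Mumford stack whose truncation is a global quotient as above. Then $\deg[X]^{\vir}$ is the orbifold Euler characteristic $\chi^{\mathrm{orb}}(X,\varphi_X)$, in which a point $x$ has weight $\chi(\varphi_{X,x})/|\operatorname{Aut}x|$. The index theorem needed for stacks is that of \cite{MT}, applied on a tube.

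\begin{proof}[Proof of Theorem~\ref{main:behrend}]
For $I\subset\{1,\dots,k\}$ let $\cA_I\subset\cA^k$ be the locus where the coordinates indexed by $I$ vanish, and let $L_I\subset\T^*\cA^k$ be its conormal bundle. The perverse sheaf $j_!\Q$ has the composition factors $\Q_{\cA_I}[\dim\cA_I]$, each occurring once. By (P2) and (P3), $\pi^\varphi$ sends such a factor to the DT sheaf of
\[X_I=X\times_{\T^*\cA^k}L_I.\]
The truncation of $X_I$ is closed in $X^{\cl}$. So Behrend's theorem gives
\[\chi^{\mathrm{orb}}(X,\pi^\varphi j_!\Q)=\sum_I\deg[X_I]^{\vir}.\]

The stack $\T^*\cA^k=[\{t_i\tau_i=0\text{ for all }i\}/\Gm^k]$ is a classical reduced complete intersection, and its components are the $L_I$. The moment map $\mu$ is Lagrangian, so $\bL_\mu\cong\bT_X[1]$. Since $X$ is quasi-smooth and Deligne--Mumford, $\mu$ is quasi-smooth. By functoriality of virtual pullbacks \cite{Man},
\[[X]^{\vir}=\mu^![\T^*\cA^k]=\sum_I\mu^![L_I]=\sum_I[X_I]^{\vir}.\]

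It remains to compare $\chi^{\mathrm{orb}}$ with the Euler characteristic of the cohomology. In the latter, a point $x$ has weight $|\operatorname{Aut}x|^{-1}\sum_g\operatorname{tr}(g)$, with traces taken on the stalk at $x$. So we must show that $\operatorname{tr}(g)=0$ for $g\neq1$.

Take a $g$-equivariant \'etale chart of $X^{\cl}$ at $x$, and embed it equivariantly in a scheme $V$ smooth over $\cA^k$. Cutting $V$ by eigenfunctions, we can make the embedding minimal at $x$. Represent $s$ by an invariant function $f$ on $V$. By \cite[Proposition 4.2]{KKPS} this is a critical chart near $x$. Since $\pi$ is representable, $g$ acts nontrivially on the normal line at $x$ of some boundary divisor of $V$. Hence $g$ has no fixed points near $x$ outside the boundary. By (P4), $\operatorname{tr}(g)$ is up to sign the trace of $g$ on the compactly supported cohomology of the closed Milnor fiber of $f$ with the boundary divisors removed. It vanishes by the Lefschetz formula for maps of finite order.
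\end{proof}

\section{Degenerations of Calabi--Yau threefolds}\label{sec:CY}

In this section $\cY\to C$ is a projective semistable degeneration of connected threefolds, smooth away from $0\in C$, with a trivialization $\Omega$ of $\omega_{\cY/C}$. We may assume that $C$ is affine and has an \'etale coordinate $t$ vanishing only at $0$. We show that proper moduli stacks of complexes become compact fibrations when $\cY_0$ is general in the sense of the introduction.

\subsection{Periods}

A flat family of classes $\gamma\in\rH^3(\cY_t,\Q)$, for small $t>0$, has the \defterm{period} $t\mapsto\int_{\cY_t}\gamma\wedge\Omega$.

\begin{lemma}\label{lm:periods}
Suppose $\cY_0$ is general. If the period of $\gamma$ extends to a holomorphic germ at $t=0$ which vanishes there, then $\gamma=0$.
\end{lemma}
\begin{proof}
The monodromy $T$ is unipotent. The period of $\gamma$ is single-valued, so $(T-1)^i\gamma$ has period zero for $i\geq1$. Replacing $\gamma$ by the last nonzero class $(T-1)^i\gamma$ with $i\geq0$, we may assume that $\gamma$ is invariant. By the local invariant cycle theorem it lifts to $\rH^3(\cY_0,\Q)$. Up to a nonzero constant, the value of the period at $0$ is the image of the lift in $\rH^3(\cY_0,\cO)\cong\C$. So the lift is zero.
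\end{proof}

\begin{lemma}\label{lm:general}
Let $\cY$ be a Tyurin degeneration. The log smooth deformations of $\cY_0$ which are not general lie in a countable union of proper analytic subsets of the deformation space. In particular, there is a Tyurin degeneration with general central fiber whose smooth fibers are deformation equivalent to those of $\cY$.
\end{lemma}
\begin{proof}
We have $\rH_5(\cY_0,\Q)=0$, so the Clemens--Schmid sequence embeds $\rH^3(\cY_0,\Q)$ in the part $W_3$ of the limit mixed Hodge structure. By \cite{KN} the log smooth deformations are unobstructed, including the smoothing direction. Those over the log point have tangent space $\rH^1(\T^{\log})\cong\rH^1(\Omega^2_{\log})$. Hence $\Omega$ and its derivatives along them span $F^2$.

Suppose that $\gamma\in\rH^3(\cY_0,\Q)$ pairs to zero with $\Omega$ on all these deformations. Then $\gamma\in(F^2)^\perp=F^2$, so $\gamma\in F^2\cap\overline{F}{}^2\cap W_3=0$. This proves the first claim.

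The polarization extends to all deformations because $\rH^2(\cY_0,\cO)=0$. The smoothing of a general member therefore defines an arc in the component of the Hilbert scheme which contains the $\cY_c$. Approximating it to high order by an algebraic curve in that component gives the second claim.
\end{proof}

\subsection{Exact structures}

For $m\geq1$ let $\bA^m\to\bA^1$ be the product of the coordinates $t_1,\dots,t_m$. Let $T_m$ be the kernel of the product map $\Gm^m\to\Gm$, and put
\[B=B_m=[(C\times_{\bA^1}\bA^m)/T_m].\]
This is a smooth stack of dimension one. The map $B\to C$ is an isomorphism away from $0$, and $B_0$ has finitely many points.

\begin{definition}
An \defterm{expansion} of $\cY$ is a flat projective morphism $\varpi\colon\fY\to B$ with $\fY$ smooth, which agrees with $\cY$ away from $0$, and for which $\Omega$ extends to a trivialization of $\omega_{\fY/B}$. Consider the derived stack of perfect complexes on the fibers of $\varpi$ with fixed nonzero rank and fixed determinant. An open substack $M$ of it is \defterm{admissible} if $M^{\cl}$ satisfies conditions (2) and (3) of Definition~\ref{def:compact}.
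\end{definition}

Fix an admissible $\pi\colon M\to B$ with universal complex $\cE$, and a tube $N$ around $M_0$. Locally on $N$ we have $t=x_1\cdots x_l$, where the $x_i$ are part of a coordinate system, and $\Omega^\bullet_{N/B}=\Omega^\bullet_{N/C}(\log N_0)$.

Write $\DR$ for the Hodge-completed derived de Rham complex. For every $Z\to B$ the trace $\varpi_*\cO\to\cO_B[-3]$ gives a natural map
\[\textstyle\int\colon\DR(Z\times_B\fY)\longrightarrow\DR(Z\times_B\fY/\fY)\longrightarrow\DR(Z/B)[-3].\]
By \cite{PTVV} (see also \cite{Par,CZZ}), the class $\omega=\int\mathrm{ch}_2(\cE)\in\rH^1(F^2\DR(M/B))$ is a relative $(-1)$-shifted symplectic structure. Over a point such a structure is always exact \cite{BBJ,Par}. In a family it need not be.

\begin{proposition}\label{prop:exact}
Suppose $\cY_0$ is general. After shrinking $C$ around $0$, the morphism $M\to B$ has a relative exact $(-1)$-shifted symplectic structure with the same underlying two-form as $\omega$.
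\end{proposition}
\begin{proof}
\emph{Step 1: Reduction to the tube.} Exact two-forms of degree $-1$ are the classes in $\rH^0(\DR/F^2)$. By the exact sequence
\[\rH^0(\DR/F^2)\longrightarrow\rH^1(F^2/F^3)\longrightarrow\rH^1(\DR/F^3),\]
it suffices to show that $\omega$ vanishes in $\rH^1(\DR(M/B)/F^3)$ near $0$. This is a finitely generated $\cO(C)$-module, since $M$ is quasi-smooth and proper over $C$. By Krull's intersection theorem it is enough to show that, for every $i$, the image of $\omega$ in $\rH^1(\DR)$ vanishes after base change to $\cO_C/t^i$.

After this base change, $\DR$ is computed by completing the relative de Rham complex of a smooth ambient stack along $M_0$ \cite{Bha,CPTVV}. Its finite-order truncations have finite-dimensional cohomology, so by GAGA we may compute it on $N$. Shrink $N$ so that the rational Betti class $\mathrm{ch}_2(\cE)$ extends from $M_0\times_B\fY$ to a class $\kappa\in\rH^4(N\times_B\fY,\Q)$. By the comparison of de Rham and Betti cohomology \cite{Har}, the class in question is a constant multiple of the completion of
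\[\textstyle\alpha=\int\kappa\in\rH^1(N,\Omega^\bullet_{N/B}).\]

We will show that $\alpha$ vanishes near $M_0$, using two facts.
\begin{enumerate}
\item[(a)] The image of $\alpha$ in $\rH^1(M_0^{\red},\cO\to\Omega^1_{M_0^{\red}/B})$ is zero, because $\omega$ lies in $F^2$.
\item[(b)] For $t\neq0$ we have $N_t\times_B\fY=N_t\times\cY_t$. So the integral of $\alpha$ over a continuous family of loops $\delta_t\subset N_t$ is, up to a constant, the period of the slant product $\kappa/\delta_t\in\rH^3(\cY_t,\Q)$.
\end{enumerate}

\emph{Step 2: Local vanishing.} By the logarithmic Poincar\'e lemma \cite[(1.13)]{Ste}, the complex $\Omega^\bullet_{N/B}|_{M_0}$ has the constant sheaf $\C\{t\}$ as its $\mathcal{H}^0$. The stalk of its $\mathcal{H}^1$ at $x$ is the free $\C\{t\}$-module on the forms $d\log x_i$, modulo their sum. Write the germ of $\alpha$ at $x$ as $\sum_ih_i(t)\,d\log x_i$.

The residue map $\Omega^1_{N/B}|_x\to\C^l/\C$ kills the differentials of all functions. So it factors through $\Omega^1_{M_0^{\red}/B}/d\cO$, and (a) shows that the $h_i(0)$ are all equal. Now $2\pi\sqrt{-1}\,(h_i-h_{i'})$ is the integral of $\alpha$ over a loop which rotates $x_i$ and $x_{i'}$ in opposite directions. By (b) and Lemma~\ref{lm:periods} it vanishes identically. Hence all germs of $\alpha$ vanish.

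\emph{Step 3: Global vanishing.} By Step 2, $\alpha$ lies in $\rH^1(M_0,\C)\otimes\C\{t\}$. A function on $M_0^{\red}$ killed by $d_B$ is locally constant on each of the finitely many fibers of $M_0\to B_0$. By continuity it is locally constant. Therefore $\rH^1(M_0,\C)$ injects into the group in (a), and $\alpha$ vanishes at $t=0$.

The local fibers $\{x_1\cdots x_l=t\}$ are connected, so every loop $\delta$ in $M_0$ can be moved off to a continuous family of loops in $N_t$. By (b), the germ $\langle\alpha,\delta\rangle\in t\,\C\{t\}$ is a multiple of a period. It vanishes by Lemma~\ref{lm:periods}.
\end{proof}

\subsection{Orientations}

For $e\geq1$, raising the coordinates and $T_m$ to the $e$-th power gives a proper flat morphism $B^{(e)}\to B$. Here $B^{(e)}$ is the stack $B_m$ for the curve with coordinate $t^{1/e}$. We denote base change along it by the superscript $(e)$. The fibers of $M$ over $c\neq0$ are unchanged, and $M^{(e)}$ again satisfies conditions (2) and (3) of Definition~\ref{def:compact}.

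\begin{definition}\label{def:logor}
A \defterm{logarithmic orientation} of $M$ is an orientation of $M^{(e)}\to B^{(e)}$, for some $e$, over an \'etale neighborhood of the point $0$ of the curve.
\end{definition}

The first half of the next proof adapts an argument of Nekrasov and Okounkov \cite{NO}.

\begin{proposition}\label{prop:orientation}
Every admissible $M$ has a logarithmic orientation.
\end{proposition}
\begin{proof}
Let $w\in\rH^2(M_0,\Z/2)$ be the reduction of $c_1(K_{M/B})$. By proper base change and the Kummer sequence, it suffices to show that $w$ vanishes on $M_0^{(e)}$ for some $e$.

Shrink $N$ so that the topological K-theory class of $\cE$ extends to a class $E$ on $N\times_B\fY$. The morphism $\varpi$ is a flat projective local complete intersection morphism, so its algebraic and topological pushforwards agree \cite{BFM}. Hence $w$ is the restriction of $c_1(\varpi_!(\overline{E}E-1))$ modulo $2$.

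Let $N_+$ be the part of $N$ over a small interval $t\in(0,\epsilon)$. Over $N_+$ the family $\fY$ is differentiably trivial, and we claim that the above class is even there. This may be tested on a finite connected complex $Z$ mapping to $N_+$. Consider the class $\chi=\varpi_!(\overline{E}_1E_2)$ on $Z\times Z$. The fiber has dimension three and trivial canonical bundle, so exchanging the factors takes $\chi$ to $-\overline\chi$. Thus $c_1(\chi)$ is symmetric. By the K\"unneth formula it has the form
\[x\otimes1+1\otimes x+\sum_{i<i'}a_{ii'}(x_i\otimes x_{i'}-x_{i'}\otimes x_i),\qquad x\in\rH^2(Z,\Z),\quad x_i\in\rH^1(Z,\Z).\]
Its restriction to the diagonal is even. This proves the claim, so $w$ maps to zero in $\rH^2(M_0,\psi_t(\Z/2)_N)$.

Taking positive roots of $t$ lifts $N_+$ compatibly to all the $N^{(e)}$. This gives a morphism
\[\operatorname*{colim}_e\,(M_0^{(e)}\to M_0)_*\Z/2\longrightarrow\psi_t(\Z/2)_N|_{M_0}.\]
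At a point where $t=x_1\cdots x_l$ it is the map
\[\operatorname*{colim}_e\rH^\bullet(\mathrm{B}(\Z/e)^{l-1},\Z/2)\longrightarrow\rH^\bullet(\mathrm{B}\Z^{l-1},\Z/2),\]
which is an isomorphism. Since $M_0$ is compact, its cohomology commutes with this colimit. So $w$ vanishes on some $M_0^{(e)}$.
\end{proof}

\subsection{Moduli of complexes}

Suppose that $\cY_0$ is general, and fix a logarithmic orientation. From now on $M$, $B$ and $C$ denote the corresponding base changes, with $C$ so small that the exact structure of Proposition~\ref{prop:exact} is defined. Then $\pi\colon M\to B$ is a compact fibration. The new curve covers all but finitely many points of the original one.

\begin{theorem}\label{thm:complexes}
For every $c\neq0$ there is an isomorphism of graded $\rH^\bullet(M)$-modules
\[\rH^\bullet(M_c,\varphi_{M_c})\cong\rH^\bullet(M_0,\pi^\varphi\psi_t\Q_B).\]
If $\fY=\cY$ and $m=1$, the right-hand side is $\rH^\bullet(M_0,\varphi_{M_0})$.
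\end{theorem}
\begin{proof}
Apply Theorem~\ref{main:nearby} to $\cG=\Q_B[1]$. For $c\neq0$, the sheaf $\Psi_c\cG$ is the skyscraper at $c$. By (P2), its perverse pullback is the DT sheaf of $M_c$ for the exact structure from Proposition~\ref{prop:exact}. By Corollary~\ref{cor:independence} this has the same cohomology as $\varphi_{M_c}$. If $m=1$, then $B=C$ and the same applies at $c=0$.
\end{proof}

For a Tyurin degeneration with $m=1$, the stack $M_0$ is open in the derived intersection of the moduli of complexes on $Y_-$ and on $Y_+$ over the moduli of complexes on $S$. So Theorem~\ref{thm:complexes} gives the Atiyah--Floer isomorphism in its original form whenever there is an admissible moduli stack without expansions.

\section{The degeneration formula}

In this section $\cY\to C$ is a Tyurin degeneration with a relatively ample class $h$, and we prove Theorem~\ref{main:degeneration}.

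\subsection{Stable pairs}

An expanded fiber is a chain $Y_-\cup\Delta_1\cup\dots\cup\Delta_l\cup Y_+$ glued along copies of $S$, where each $\Delta_i$ is the $\bP^1$-bundle over $S$ compactifying the normal bundle. Li \cite{Li} constructed an expansion $\fY\to B_m$ with these fibers; see \cite{GHH} for its projectivity. Its fiber over a point has one double surface for each vanishing coordinate $t_i$, and these occur along the chain in the order of the indices. The stack $B_m$ is \'etale over the stack of all expansions \cite{ACFW}.

We use the following results from \cite{LW} and \cite[\S3.9]{MPT}.
\begin{itemize}
\item Consider stable pairs $\cO\to F$ of class $(\beta,n)$ on the smooth and expanded fibers, such that $F$ is normal to the double surfaces, the cokernel is disjoint from them, and the automorphism group is finite. They form a Deligne--Mumford stack $P$, proper over $C$.
\item The complexes $[\cO\to F]$ are perfect, and their deformations with trivial determinant are the deformations of the pairs. The same holds for the relative moduli stacks $P_{n_\pm}(Y_\pm/S,\beta_\pm)$. This defines the derived structures and the virtual classes.
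\item Cutting along a double surface identifies the pairs with a marked double surface of splitting type $\eta$ with $P^\eta_-\times_{S^{[k]}}P^\eta_+$.
\end{itemize}

We may assume that $P_0$ is not empty. Only finitely many splittings occur in it. Number them $\eta_1,\dots,\eta_m$ so that $(h\cdot\beta_-,n_-)$ is nondecreasing in the lexicographic order.

\begin{lemma}\label{lm:admissible}
The stack $P$ is an admissible moduli stack for the expansion $\fY\to B_m$. The locus $\{t_i=0\}$ in $P$ is $P^{\eta_i}_-\times_{S^{[k]}}P^{\eta_i}_+$.
\end{lemma}
\begin{proof}
We first check that $(h\cdot\beta_-,n_-)$ increases strictly along the double surfaces of any pair in $P_0$. Across a component $\Delta$, the degree $h\cdot\beta_-$ increases unless $F|_\Delta$ is supported on fibers of $\Delta\to S$. In that case $n_-$ changes by $\chi(F|_\Delta)-k$. Trivialize $\Delta$ near these fibers and push $F|_\Delta$ forward to $\bP^1$. We obtain a vector bundle of rank $k$ which is generically generated by the sections coming from functions on $S$. Hence $\chi(F|_\Delta)\geq k$. If equality holds, the bundle is trivial and is generated by these sections. Then the pair on $\Delta$ is pulled back from $S$ and has infinitely many automorphisms, which is excluded.

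Now consider the relative moduli scheme of stable pairs for Li's family over $C\times_{\bA^1}\bA^m$. It is projective over the base and has a $T_m$-linearized ample line bundle. Let $P'$ be the set of pairs which define points of $P$ and have type $\eta_i$ along the $i$-th double surface whenever $t_i=0$. It is open, because the type is locally constant on $\{t_i=0\}$.

The morphism $[P'/T_m]\to P$ is \'etale. For each nonempty $I\subset\{1,\dots,m\}$ there is exactly one $T_m$-orbit on which the vanishing coordinates are those in $I$, and its stabilizer is the group of scalings of the components $\Delta_i$. Together with the first paragraph, this shows that the morphism is bijective on points and on automorphism groups. So it is an isomorphism.

The complement of the zero section in the dual of the ample bundle on $P'$ is quasi-affine, and its quotient by $T_m\times\Gm$ is $P$. This proves admissibility. The last claim follows by cutting along the $i$-th double surface.
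\end{proof}

\subsection{Logarithmic Lagrangian intersections}

Fix $\eta=\eta_i$. The divisor $\{t_i=0\}\subset B_m$ is $\cA^{i-1}\times\cA^{m-i}$. Restricting $\pi$ to it gives
\[\pi_\eta\colon P^\eta_-\times_{S^{[k]}}P^\eta_+\longrightarrow\cA^{i-1}\times\cA^{m-i}.\]
The two components of $\pi_\eta$ classify the boundary divisors of $P^\eta_-$ and $P^\eta_+$, along which $Y_-$ and $Y_+$ expand. Perfect complexes glue along $S$, so the source is the derived fiber product. By the gluing theorem of \cite{Cal}, the restriction of $\omega$ is the symplectic structure of an intersection of relative Lagrangians in $S^{[k]}$.

When $\cY_0$ is general, Proposition~\ref{prop:exact} provides an exact structure on $\pi_\eta$. A logarithmic orientation orients the base change of $\pi_\eta$ along the $e$-th power map of $\cA^{m-1}$. We use the same notation for this base change.

\begin{definition}\label{def:HF}
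The \defterm{logarithmic Lagrangian intersection cohomology} of $P^\eta_-$ and $P^\eta_+$ is
\[\HF^\bullet(P^\eta_-,P^\eta_+)=\rH^\bullet\bigl(P^\eta_-\times_{S^{[k]}}P^\eta_+,\ \pi_\eta^\varphi(j_!\Q\boxtimes j_*\Q)\bigr).\]
\end{definition}

By Corollary~\ref{cor:independence} this depends only on the derived fiber product, its boundary divisors and its orientation. In particular, it does not depend on the smoothing. If the boundary is empty, it is the cohomology of the usual DT sheaf.

\begin{proof}[Proof of Theorem~\ref{main:degeneration}]
Lemma~\ref{lm:admissible} and Proposition~\ref{prop:orientation} give a logarithmic orientation. Part (1) is Theorem~\ref{thm:complexes}.

For (2), filter $B_0$ by the closed substacks $\{t_1\cdots t_i=0\}$. The successive differences are
\[B_0^i=\{t_1\cdots t_{i-1}\neq0,\ t_i=0\}=\mathrm{pt}\times\cA^{m-i}.\]
For a reduced normal crossing divisor, the restriction of the nearby cycles to a component is the $*$-extension of the constant sheaf from the open stratum of that component. So $\psi_t\Q_B|_{B_0^i}=j_*\Q$, and its extension by zero is the perverse sheaf $j_!\Q\boxtimes j_*\Q$ on $\{t_i=0\}$. Hence $\psi_t\Q_B$ has a filtration in $\Perv(B)$ with these $m$ graded pieces. Apply the exact functor $\pi^\varphi$ and use (P2). The spectral sequence of the resulting filtration is the one in (2).

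For (3), note that $j_!\Q\boxtimes j_*\Q$ and $j_!\Q\boxtimes j_!\Q$ have the same composition factors. The morphism $\pi_\eta$ is representable, by the presentation $P=[P'/T_m]$. So Theorem~\ref{main:behrend} identifies $\chi(\HF^\bullet)$ with the degree of the virtual class of the source of $\pi_\eta$. The $e$-th power map of $\cA^{m-1}$ is proper of degree one, so taking roots does not change this degree. For a derived fiber product over the smooth variety $S^{[k]}$, the degree is the stated intersection number.

In the situation of (4), the loci $\{t_i=0\}$ are disjoint and open in $P_0$, and their boundaries are empty. So the filtration splits, and its graded pieces are the DT sheaves of these loci. Corollary~\ref{cor:independence} completes the proof.
\end{proof}

\begin{remark}
The same proof applies to the Li--Wu stacks of ideal sheaves, with the relative Hilbert scheme in place of the moduli scheme of pairs. In Lemma~\ref{lm:admissible} the sheaf on $\bP^1$ may then have torsion, which only increases its Euler characteristic.
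\end{remark}

\end{document}
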